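\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\alph*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\DC}{\mathbb{C}}
\newcommand{\DR}{\mathbb{R}}
\newcommand{\DQ}{\mathbb{Q}}
\newcommand{\DZ}{\mathbb{Z}}
\newcommand{\DP}{\mathbb{P}}
\newcommand{\DF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dcb}{\mathcal{D}^{\op{b}}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Ho}{\op{H}}
\newcommand{\Perv}{\op{Perv}}
\newcommand{\dgPer}{\op{dgPer}}
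\newcommand{\dgFlag}{\op{dgFlag}}
\newcommand{\sgn}{\op{sgn}}
\newcommand{\git}{/\!\!/}
\newcommand{\ol}{\overline}
\newcommand{\define}[1]{\textbf{#1}}

\begin{document}

\title[Formality of Equivariant Derived Categories]
{Formality and Non-Formality of Equivariant Derived Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Equivariant Derived Category, Formality, Soergel--Lunts
Conjecture, Complexity, Spherical Variety, Extension Algebra.}
\subjclass[2020]{14F08, 14L30, 14M27, 18G80}

\begin{abstract}
Let a complex connected reductive group act on a variety with finitely
many orbits. If the action has complexity at most one, we show that the
equivariant derived category is equivalent to the perfect derived
category of the extension algebra of the simple equivariant perverse
sheaves. We then construct a smooth projective variety of complexity two
for which no such equivalence exists. This disproves the conjecture of
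Soergel and Lunts.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $H$ be a complex affine algebraic group acting with finitely many
orbits on a complex variety $X$. We write $\dcb_{H,c}(X)$ for the bounded
constructible equivariant derived category \cite{BL} with coefficients in
a field $k$, which is $\DR$ or $\DC$. Up to isomorphism there are
finitely many simple equivariant perverse sheaves. Let $\IC_H(X)$ be their
direct sum and $\cE=\Ext(\IC_H(X))$ its extension algebra, regarded as a
differential graded (dg) algebra with zero differential. The thick
subcategory generated by $\cE$ in the derived category of right dg
$\cE$-modules is denoted by $\dgPer(\cE)$. We call the action
\define{formal} if there is a triangulated equivalence
\begin{equation}
  \label{eq:formal}
  \dcb_{H,c}(X) \cong \dgPer(\cE)
\end{equation}
that maps $\IC_H(X)$ to $\cE$.

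Schn\"urer \cite{Sch} proved that the action of a Borel subgroup on a
partial flag variety is formal. His theorem is a case of a conjecture of
Lunts and Soergel (\cite[0.1.3]{Lunts}, \cite[4]{Soergel}), which predicts
an equivalence \eqref{eq:formal} whenever $H$ is reductive and $X$ is
projective. In this article we prove the conjecture in complexity at most
one and disprove it in complexity two. Recall that the \define{complexity}
of an irreducible variety with an action of a connected reductive group is
the codimension of a general orbit of a Borel subgroup.

\begin{theorem}[{cf.\ Theorem~\ref{t:complexity-one}}]
  \label{t:intro-positive}
  Let a connected reductive group $G$ act on a variety $X$ with finitely
  many orbits, all of complexity at most one. Then the action is formal.
\end{theorem}

No smoothness, normality or completeness is assumed. Complexity does not
increase on passing to a $G$-stable subvariety \cite{Vinberg}, so for
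irreducible $X$ the hypothesis says that $X$ has complexity at most one.
In particular the conjecture holds for all spherical varieties.

\begin{theorem}[{cf.\ Theorem~\ref{t:counterexample}}]
  \label{t:intro-negative}
  Let $G=\op{PGL}_2\times\op{SL}_2\times(\DC^*)^2$. There is a smooth
  connected projective $G$-variety $X$ of dimension eight and complexity
  two, with finitely many orbits, such that $\dcb_{G,c}(X)$ and
  $\dgPer(\Ext(\IC_G(X)))$ are not equivalent as triangulated categories.
\end{theorem}

Theorem~\ref{t:intro-negative} excludes every triangulated equivalence,
whatever it does to the simple perverse sheaves.
Theorem~\ref{t:intro-positive} comes from a local criterion that also
applies to non-reductive groups. A \define{small slice} at $x\in X$
consists of a connected reductive subgroup $R$ of the stabilizer $H_x$ and
an $R$-stable affine locally closed subvariety $Z\ni x$ such that the
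action map $H\times Z\to X$ is smooth and $\dim Z\git R\le 1$.

\begin{theorem}[{cf.\ Theorem~\ref{t:slices}}]
  \label{t:intro-slices}
  If every $H$-orbit in $X$ contains a point with a small slice, then the
  action is formal.
\end{theorem}

For example, let $Q$ be a parabolic subgroup of $G$. Every $Q$-orbit in a
partial flag variety $G/P$ contains a fixed point of a maximal torus
$T\subset Q$, and the translate $Z$ of the big cell centered at that point
satisfies $Z\git T=\op{pt}$. So Theorem~\ref{t:intro-slices} contains the
main theorem of \cite{Sch} and its parabolic version from \cite{SVW}.

By \cite{SchPerf}, $\dgPer(\cE)$ has a bounded t-structure whose heart is
of finite length and whose simple objects are the indecomposable summands
of $\cE$. This heart is equivalent to the category $\dgFlag(\cE)$ of dg
modules with a finite filtration by such summands. Hence the equivalences
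in Theorems~\ref{t:intro-positive} and \ref{t:intro-slices} are t-exact
and identify the category of equivariant perverse sheaves with
$\dgFlag(\cE)$.

Besides flag varieties, formality was known for a point
\cite[12.7.2]{BL}, for affine and projective toric varieties \cite{Lunts},
for smooth complete symmetric varieties \cite{Guillermou}, and for
projective toroidal embeddings of reductive groups \cite{Joshua}.
Soergel, Virk and Wendt \cite{SVW} treated parabolic actions on flag
varieties and on symmetric varieties, and Borel actions on wonderful group
compactifications. Their method and that of \cite{Sch} deduce formality
from pointwise purity, and so does our proof of
Theorem~\ref{t:intro-slices}. For spherical varieties the local input is
close to the vanishing of odd local intersection cohomology proved by
Brion and Joshua \cite{BJ}. We know of no earlier result covering
complexity one, and of no earlier counterexample to the conjecture.

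\medskip

The proofs fall into three steps.

\textbf{Step 1} (see section~\ref{sec:dg}).
The category $\dcb_{H,c}(X)$ always has a strong generator, whereas
$\dgPer(\cE)$ has one only if the graded algebra $\cE$ has finite global
dimension. So an equivalence \eqref{eq:formal} forces the matrix of
Poincar\'e series of the extension groups between simple perverse sheaves
to have a polynomial inverse. Under a purity hypothesis, finite global
dimension of extension algebras was proved by Kato \cite{Kato}. We use it
as an obstruction.

\textbf{Step 2} (see section~\ref{sec:formality}).
Kinjo \cite{Kinjo} showed that direct image along $[Z/R]\to Z\git R$
preserves purity. For a small slice the target is at most a curve, and
finiteness of the number of orbits makes the resulting local systems have
finite monodromy. This gives pointwise purity. In complexity at most one,
the local structure theorem supplies small slices.

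\textbf{Step 3} (see section~\ref{sec:counterexample}).
We start from the rank one local system on an open subset of $\DC^3$ given
by the square root of
\begin{equation*}
  1+\frac{z}{uv}+\frac{(uv)^2}{z}.
\end{equation*}
Its intersection complex has impure stalks along two lines, for the same
reason that some plane curve singularities have monodromy of infinite
order \cite{ACampo}. We realize $\DC^3$ as a slice in a smooth projective
toric sixfold on which a Borel subgroup of $G$ acts with finitely many
orbits. As in generalized Springer theory, a central character singles out
a small block. It has four simple objects, and its matrix of Poincar\'e
series violates Step~1. Steps 1 and 3 use no Hodge theory and work over
any coefficient field of characteristic zero.

\medskip

Our results leave open whether the action of a Borel subgroup on an
arbitrary spherical variety is formal.

\section{Perfect DG Modules and Poincar\'e Matrices}
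\label{sec:dg}

In this section and the next, $H$ acts on $X$ with finitely many orbits,
and $\cD=\dcb_{H,c}(X)$. We put $\Ext^n(M,N)=\Hom(M,N[n])$ and
$\Ext(M,N)=\bigoplus_n\Ext^n(M,N)$. The inclusion of an orbit $O$ is
denoted by $i_O$. Adding one orbit at a time and using the long exact
sequences gives a spectral sequence
\begin{equation}
  \label{eq:orbits}
  \bigoplus_O \Ext(i_O^*M,i_O^!N)\ \Longrightarrow\ \Ext(M,N).
\end{equation}

\subsection{Strong Generators}

Let $V$ be an object of a triangulated category. Let $\langle V\rangle_1$
consist of the direct summands of finite sums of shifts of $V$. Let
$\langle V\rangle_n$ consist of the direct summands of extensions of an
object of $\langle V\rangle_{n-1}$ by an object of $\langle V\rangle_1$.
The category is \define{strongly generated} if it equals
$\langle V\rangle_n$ for some $V$ and $n$. In that case it also equals
$\langle V'\rangle_{n'}$, for some $n'$, whenever $V'$ generates it as a
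thick subcategory (see \cite[3]{Rouquier}).

\begin{lemma}
  \label{l:strong}
  The category $\cD$ is strongly generated, and $\cE$ is noetherian.
\end{lemma}

\begin{proof}
  Let $O=H/K$ be an orbit and $\cV_O$ the equivariant local system given
  by the regular representation of $\pi_0(K)$. The ring
  $A=\Ext(\cV_O,\cV_O)$ is the skew group ring of $\pi_0(K)$ over the
  polynomial ring $\Ho^*(BK^0)$. It has finite global dimension $r$ and is
  a finite module over the noetherian ring $\Ho^*(BH)$. Since $\cV_O$
  generates $\dcb_{H,c}(O)$ as a thick subcategory, $\Ext(\cV_O,N)$ is a
  finitely generated $A$-module for each object $N$ of this category, and
  it vanishes only if $N=0$.

  Choose $P\to N$ with $P\in\langle\cV_O\rangle_1$ that induces a
  projective cover of this module. If the module is projective, then
  $P\to N$ is an isomorphism. Otherwise the module attached to the cone has
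  smaller projective dimension. By induction,
  $N\in\langle\cV_O\rangle_{r+1}$.

  Every $M\in\cD$ is an iterated extension of the objects
  $i_{O!}i_O^*M$, one for each orbit. So $\cD$ is strongly generated by
  $\bigoplus_O i_{O!}\cV_O$. By \eqref{eq:orbits}, $\cE$ is a finite module
  over the central ring $\Ho^*(BH)$, hence noetherian.
\end{proof}

\begin{lemma}
  \label{l:ghost}
  If $\dgPer(\cE)$ is strongly generated, then every finitely generated
  graded $\cE$-module has a finite resolution by finitely generated graded
  projective modules.
\end{lemma}

\begin{proof}
  We use the ghost argument (cf.\ \cite{Rouquier}). Say
  $\dgPer(\cE)=\langle\cE\rangle_n$. Call a morphism in the derived
  category of dg modules a ghost if it induces zero on cohomology. A
  morphism from an object of $\langle\cE\rangle_1$ becomes zero when it is
  followed by a ghost. By induction, a morphism from an object of
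  $\langle\cE\rangle_n$ becomes zero when it is followed by $n$ ghosts.

  The algebra $\cE$ is noetherian and non-negatively graded, and $\cE^0$
  is semisimple. So the given module has a minimal graded projective
  resolution $\dots\to P_1\to P_0$ with finitely generated terms. Let
  $P_{\ge i}$ be the total dg module of $\dots\to P_{i+1}\to P_i$, and
  $P_{\le n}$ that of $P_n\to\dots\to P_0$. The cohomology of $P_{\ge i}$
  is represented by elements of $P_i$, so the projection
  $P_{\ge i}\to P_{\ge i+1}$ is a ghost. As $P_{\le n}$ is perfect, the
  composition
  \begin{equation*}
    P_{\le n}\to P_{\ge 0}\to P_{\ge n}\to (P_n/P_n\cE^{>0})[n]
  \end{equation*}
  vanishes in the derived category. It is therefore null-homotopic, since
  $P_{\le n}$ is homotopically projective. The differential of the source
  has image in $P_{\le n}\cE^{>0}$, and the target has zero differential
  and is killed by $\cE^{>0}$. So the composition is the zero map. It is
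  also surjective, and $P_n=0$ by Nakayama's lemma.
\end{proof}

\subsection{Poincar\'e Matrices}

Let $(L_i)_{i\in I}$ be the simple equivariant perverse sheaves. The
\define{Poincar\'e matrix} $C=(c_{ij})_{i,j\in I}$ has the entries
\begin{equation*}
  c_{ij}=\sum_{n\ge0}\dim\Ext^n(L_i,L_j)\,q^n\in\DZ[[q]].
\end{equation*}

\begin{proposition}
  \label{p:obstruction}
  If $\cD$ and $\dgPer(\cE)$ are equivalent as triangulated categories,
  then $C$ has an inverse with entries in $\DQ[q]$.
\end{proposition}

\begin{proof}
  Let $e_i\in\cE^0$ be the projector onto $L_i$. To a finitely generated
  graded module $N$ attach the column vector of the Poincar\'e series of
  the spaces $Ne_i$. The projective module $e_j\cE$ gives the $j$-th column
  of $C$. Its simple quotient $e_j\cE^0$ gives $\dim\op{End}(L_j)$ times
  the $j$-th unit vector. By Lemmas~\ref{l:strong} and \ref{l:ghost}, the
  minimal resolution of this simple module is finite. Taking the
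  alternating sum expresses the $j$-th unit vector as a $\DQ[q]$-linear
  combination of the columns of $C$.
\end{proof}

\section{Formality in Complexity at Most One}
\label{sec:formality}

\subsection{Purity and Formality}

We use mixed Hodge modules \cite{Saito} on quotient stacks, as constructed
by Tubach \cite{Tubach}. They form symmetric monoidal stable
$\infty$-categories with the six operations and weights, and these
structures are compatible with passage to the underlying sheaves. A graded
mixed Hodge structure $V^*$ is called \define{pure} if each $V^n$ is pure
of weight $n$. The cohomology of the classifying space of an affine
algebraic group is pure.

For an orbit $O=H/K$ of dimension $d$, let $\nu:X_O\to X$ be the
normalization of $\ol O$ in the finite cover $H/K^0\to O$. Put
\begin{equation*}
  \widetilde M_O=\nu_*\widetilde{\IC}(X_O)[-d],
  \qquad \widetilde M=\bigoplus_O\widetilde M_O,
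\end{equation*}
where $\widetilde{\IC}$ denotes the intersection Hodge module. Then
$\widetilde M$ is a pure complex of weight zero on $[X/H]$. Its underlying
object $M\in\cD$ is a direct sum of shifts of simple perverse sheaves, and
every $L_i$ occurs in it.

The following principle is well known in several settings (cf.\
\cite{Sch,SVW}). We give the argument in the form we need.

\begin{proposition}
  \label{p:pure-formal}
  If all stalks of $\widetilde M$ have pure cohomology, then the action is
  formal.
\end{proposition}

\begin{proof}
  Each $\widetilde M_O$ is self-dual up to shift and twist, so the stalks
  of $i_O^!\widetilde M$ are pure as well. For $x\in O$, the group
  $\Ext(i_O^*M,i_O^!M)$ is computed by a spectral sequence that starts with
  \begin{equation*}
    \big(\Ho^*(BH_x^0)\otimes
    \Hom(\Ho^*(M_x),\Ho^*((i_O^!M)_x))\big)^{\pi_0(H_x)}.
  \end{equation*}
  It is therefore pure, and by \eqref{eq:orbits} so is $\Ext(M,M)$.

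  Let $p:[X/H]\to\op{pt}$. Then
  $\widetilde A=p_*\mathcal{H}om(\widetilde M,\widetilde M)$ is an
  associative algebra in the derived $\infty$-category of ind-mixed Hodge
  structures. Its underlying algebra over $k$ is the derived endomorphism
  algebra of $M$. By \cite{Deligne}, the functors $V\mapsto V_\DR$ and
  $V\mapsto\op{gr}^WV_\DR$ from mixed Hodge structures to real vector
  spaces are isomorphic as exact tensor functors. So the derived
  endomorphism algebra of $M$ lifts to an associative algebra in the
  derived $\infty$-category of graded vector spaces. By rectification
  \cite[4.1.8.4]{Lurie} it is represented by a dg algebra
  $A=\bigoplus A^{n,w}$ with a second grading $w$ that is preserved by the
  differential.

  By purity, the cohomology of $A$ lives on the diagonal $n=w$. As in
  \cite[2.2]{Sch}, the dg subalgebra
  \begin{equation*}
    \bigoplus_{n<w}A^{n,w}\ \oplus\ \bigoplus_n\ker(d|_{A^{n,n}})
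  \end{equation*}
  maps quasi-isomorphically both to $A$ and to its cohomology $\Ext(M,M)$.

  The category $\cD$ is idempotent complete and is generated by $M$ as a
  thick subcategory. Derived Morita theory \cite{Keller} now gives an
  equivalence $\cD\cong\dgPer(\Ext(M,M))$ that maps $M$ to the free
  module. Since $\IC_H(X)\in\langle M\rangle_1$, it is mapped to a graded
  projective module with zero differential. This module is a generator,
  and its endomorphism dg algebra is $\cE$. A second application of Morita
  theory finishes the proof.
\end{proof}

\subsection{Small Slices}

Let a reductive group $R$ act on an affine variety $Z$, and let
$h:[Z/R]\to Z\git R$ be the quotient map. Kinjo's theorem
\cite[Theorem~1.1]{Kinjo} states that, on bounded below constructible
complexes, $h_*$ commutes with arbitrary base change and maps pure Hodge
complexes to pure Hodge complexes of the same weight.

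\begin{lemma}
  \label{l:kempf-ness}
  Let $R$ be connected, $\cF\in\dcb_{R,c}(Z)$, and let $z\in Z$ have a
  closed orbit. Then restriction induces an isomorphism
  $\Ho^*((h_*\cF)_{h(z)})\cong\Ho^*_{R_z}(\cF_z)$.
\end{lemma}

\begin{proof}
  Let $\Phi\subset Z$ be the fiber over $h(z)$. By base change the left
  side is $\Ho^*_R(\Phi,\cF)$, and the right side is $\Ho^*_R(Rz,\cF)$. It
  suffices to show that $\Ho^*(\Phi,\cF)\to\Ho^*(Rz,\cF)$ is bijective.

  Embed $\Phi$ as a closed subvariety of a representation of $R$, and let
  $\phi$ be the square of a Hermitian norm that is invariant under a
  maximal compact subgroup. By \cite{KN}, a point of $\Phi$ is critical
  for the restriction of $\phi$ to its orbit only if it belongs to the set
  $\Phi_0$ where $\phi|_\Phi$ attains its minimum $m$, and
  $\Phi_0\subset Rz$. Choose an $R$-stable Whitney stratification adapted
  to $\cF$. Then $\phi$ is a proper stratified submersion over
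  $(m,\infty)$. By Thom's isotopy lemma, restriction gives
  $\Ho^*(\Phi,\cF)\cong\Ho^*(\Phi_0,\cF)$. The same holds with $Rz$ in
  place of $\Phi$.
\end{proof}

\begin{proposition}
  \label{p:stalk}
  If $x\in X$ has a small slice, then every bounded pure Hodge complex of
  weight zero on $[X/H]$ has a pure stalk at $x$.
\end{proposition}

\begin{proof}
  Let $(R,Z)$ be the slice. The map $[Z/R]\to[X/H]$ is smooth, so the
  pullback $\cF$ of the given complex is pure of weight zero. Hence
  $h_*\cF$ is pure of weight zero on $Z\git R$, which has dimension at most
  one. Its perverse cohomology objects are direct sums of skyscrapers and
  of intermediate extensions of polarizable variations of Hodge structure
  on curves.

  We claim that these variations have finite monodromy. Fix a
  one-dimensional component of $Z\git R$. By Luna's stratification
  \cite{Luna}, it is dominated by a smooth connected curve
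  $\Gamma\subset Z$ whose points have closed $R$-orbits and a common
  stabilizer $R_1$. After shrinking $\Gamma$, we may assume that it lies in
  a single $H$-orbit. Then the local systems $\mathcal{H}^b(\cF)|_\Gamma$
  have finite monodromy, because they are restrictions of equivariant local
  systems on that orbit.

  By Lemma~\ref{l:kempf-ness}, the pullback of $h_*\cF$ to $\Gamma$ is the
  direct image of $\cF$ along $\Gamma\times BR_1\to\Gamma$. Its cohomology
  sheaves are iterated extensions of subquotients of the local systems
  $\Ho^a(BR_1^0)\otimes\mathcal{H}^b(\cF)|_\Gamma$. A polarizable variation
  on a curve has semisimple monodromy, so the claim follows.

  A polarizable variation with finite monodromy becomes constant on a
  finite cover. Its intermediate extension is thus a direct summand of the
  direct image of a constant variation under a finite map from a smooth
  curve. Consequently all stalks of $h_*\cF$ are pure. By
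  Lemma~\ref{l:kempf-ness}, $\Ho^*_R(\cF_x)$ is pure.

  We know that $\Ho^n(\cF_x)$ has weights $\le n$ for all $n$. Suppose
  that a weight $w<n$ occurs, with $n$ minimal. Consider the spectral
  sequence
  \begin{equation*}
    E_2^{a,b}=\Ho^a(BR)\otimes\Ho^b(\cF_x)
    \ \Longrightarrow\ \Ho^{a+b}_R(\cF_x).
  \end{equation*}
  No differential ends at $E^{0,n}$. By minimality of $n$, those that start
  there have targets of pure weight $n+1$. So the weight $w$ survives in
  $\Ho^n_R(\cF_x)$, a contradiction.
\end{proof}

Propositions~\ref{p:pure-formal} and \ref{p:stalk} together give the
following.

\begin{theorem}
  \label{t:slices}
  If every $H$-orbit in $X$ contains a point with a small slice, then the
  action is formal. \qed
\end{theorem}

\subsection{Formality of Varieties of Complexity at Most One}

\begin{theorem}
  \label{t:complexity-one}
  Let a connected reductive group $G$ act on a variety $X$ with finitely
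  many orbits, all of complexity at most one. Then the action is formal.
\end{theorem}

\begin{proof}
  For each orbit $O$, the $G$-variety $X_O$ is normal and irreducible, has
  finitely many orbits, and has the same complexity as $O$. The stalks of
  $\widetilde M_O$ are direct sums of stalks of
  $\widetilde{\IC}(X_O)[-\dim O]$. By Propositions~\ref{p:pure-formal} and
  \ref{p:stalk}, it suffices to find a small slice at some point of each
  orbit $O'$ of $X_O$.

  Let $X'$ be the complement of $\ol{O'}\setminus O'$ in $X_O$, so that
  $O'$ is closed in $X'$. The local structure theorem (\cite{BLV},
  \cite[\S4]{Timashev}) provides a parabolic subgroup $P=P_u\rtimes L$ and
  an $L$-stable affine locally closed subvariety $Z_0\subset X'$ meeting
  $O'$ such that $P_u\times Z_0\to X'$ is an open embedding. An
  $L$-invariant function on $Z_0$ extends to a $P$-invariant rational
  function on $X'$. The complexity of $X'$ is the transcendence degree of
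  the field of rational functions invariant under a Borel subgroup. Hence
  $\dim Z_0\git L\le1$.

  The closed subset $Z_0\cap O'$ of $Z_0$ contains a closed $L$-orbit
  $Lx$. By Luna's slice theorem \cite{Luna}, $L_x$ is reductive, and there
  is an $L_x$-stable affine locally closed subvariety $Z\ni x$ such that
  $L\times_{L_x}Z\to Z_0$ and $Z\git L_x\to Z_0\git L$ are \'etale. Then
  $P\times Z\to X'$ is smooth, and by equivariance so is $G\times Z\to X'$.
  Thus $(L_x^0,Z)$ is a small slice at $x$.
\end{proof}

\section{A Counterexample in Complexity Two}
\label{sec:counterexample}

Let $\sgn$ be the rank one local system on $\DC^*$ with monodromy $-1$.
Its cohomology with compact supports vanishes.

\subsection{A Local Computation}
\label{sec:local}

Let $S=\DC^3$ with coordinates $u,v,z$, and put
\begin{equation*}
  s_1=\frac{z}{uv},\qquad s_2=\frac{(uv)^2}{z},\qquad f=1+s_1+s_2.
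\end{equation*}
The function $f$ is invariant under the $\DC^*$-action
$\lambda\cdot(u,v,z)=(\lambda u,\lambda^{-1}v,z)$. Let
$\cK\in\dcb_{\DC^*,c}(S)$ be the intersection complex of the local system
$f^*\sgn$ on $\{uvzf\ne0\}$. It is Verdier self-dual. Let $\ell_1$ be the
$u$-axis, $\ell_2$ the $v$-axis, and
$j_i:\ell_i\setminus\{0\}\to\ell_i$ the inclusion. Direct images are
derived.

\begin{lemma}
  \label{l:local}
  For $i=1,2$, the $*$-restriction of $\cK$ to $\ell_i$ is $j_{i*}k[2]$,
  and the $!$-restriction is $j_{i!}k$.
\end{lemma}

\begin{proof}
  The first three rows of the following table define vectors
  $r_1,\dots,r_7\in\DZ^3$. The last two rows give the values of the
  corresponding monomial valuations on $s_1$ and $s_2$.
  \begin{equation*}
    \begin{array}{c|rrrrrrr}
          & r_1 & r_2 & r_3 & r_4 & r_5 & r_6 & r_7\\ \hline
      u   & 1 & 0 & 1 & 0 & 1 & 0 & 0\\
      v   & 0 & 1 & 0 & 1 & 0 & 1 & 0\\
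      z   & 0 & 0 & 1 & 1 & 2 & 2 & 1\\ \hline
      s_1 & -1 & -1 & 0 & 0 & 1 & 1 & 1\\
      s_2 & 2 & 2 & 1 & 1 & 0 & 0 & -1
    \end{array}
  \end{equation*}
  The five cones spanned by three consecutive $r_i$ are unimodular and
  subdivide the positive octant. They define a proper toric morphism
  $\pi:\ol S\to S$, with $\ol S$ smooth, that is an isomorphism outside
  $\ell_1\cup\ell_2$. The toric divisors $D_i$ and $D_j$ meet if and only
  if $|i-j|\le2$.

  The table shows that $f/s_1$ is a unit near $D_1\cup D_2$ and that
  $f/s_2$ is a unit near $D_7$. The complement $S'$ of
  $D_1\cup D_2\cup D_7$ is covered by the charts of the cones
  $\langle r_3,r_4,r_5\rangle$ and $\langle r_4,r_5,r_6\rangle$. In these
  charts
  \begin{align*}
    (u,v,z)&=(x_3x_5,\ x_4,\ x_3x_4x_5^2),& f&=1+x_5+x_3x_4,\\
    (u,v,z)&=(x'_5,\ x'_4x'_6,\ x'_4(x'_5x'_6)^2),& f&=1+x'_4+x'_5x'_6,
  \end{align*}
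  where $x_i$ and $x'_i$ are local equations of $D_i$. So the divisor of
  $f$ on $\ol S$ has normal crossings and multiplicities $\pm1$. The local
  system $f^*\sgn$ on its complement has monodromy $-1$ around each
  component, so its $!$- and $*$-extensions to $\ol S$ agree. Call this
  extension $\cL$. Then $\cK'=\pi_*\cL[3]$ is self-dual. Since $\cL$
  vanishes outside $S'$, the stalks of $\pi_*\cL$ are the compactly
  supported cohomology groups of the fibers of $S'\to S$ with coefficients
  in $\cL$.

  Call an affine line in $S'$ \emph{acyclic} if $f$ restricts to a
  non-constant affine function on it. The compactly supported cohomology of
  $\cL$ on such a line vanishes. We read off the fibers from the charts.
  \begin{enumerate}
  \item Over a non-zero point of $\ell_1\cup\ell_2$, the fiber consists of
    two acyclic lines meeting in one point, where $f=1$. Its cohomology is
    $k$ in degree $1$.
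  \item Over the origin, the fiber is a projective line on which $f=1$,
    with two acyclic lines attached at distinct points. Its cohomology is
    $\Ho^*_c(\DC^*)$, which is $k$ in degrees $1$ and $2$.
  \end{enumerate}
  So $\mathcal{H}^{-2}(\cK')$ has one-dimensional support,
  $\mathcal{H}^{-1}(\cK')$ is supported at the origin, and the higher
  cohomology sheaves vanish. Together with self-duality, this shows that
  $\cK'=\cK$.

  The preimage of $\ell_1$ in $S'$ is the disjoint union of the plane
  $x_4=0$ in the first chart and the plane $x'_6=0$ in the second. On these
  planes $f=1+x_5$ and $f=1+x'_4$, respectively. The K\"unneth formula
  gives $\Ho^*_c(\ell_1,\cK|_{\ell_1})=0$. For a $\DC^*$-equivariant
  complex on $\ell_1$, this group is the cohomology of the costalk at the
  origin. Hence $\cK|_{\ell_1}\cong j_{1*}j_1^*(\cK|_{\ell_1})$. As $\DC^*$
  acts simply transitively on $\ell_1\setminus\{0\}$, (a) gives
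  $\cK|_{\ell_1}\cong j_{1*}k[2]$.

  The case of $\ell_2$ follows by exchanging $u$ and $v$. The statement
  about $!$-restrictions follows by duality.
\end{proof}

\subsection{Construction of the Variety}
\label{sec:variety}

Consider $\DC^6$ with coordinates $u,v,y',z,z',w$, and put $y=uv$. Let the
torus $T=(\DC^*)^4$, with coordinates $t_1,t_2,t_3,\tau$, scale the six
coordinates by the following characters.
\begin{equation}
  \label{eq:weights}
  \begin{array}{c|c|c|c|c|c}
    u & v & y' & z & z' & w\\ \hline
    t_1 & t_2 & \tau^2t_1t_2t_3^{-1} & t_3 & \tau^2t_3(t_1t_2)^{-2} & \tau^2
  \end{array}
\end{equation}
Let $(a,b)\in U=\DC^2$ fix $u,v,z$ and act on the other coordinates by
\begin{equation}
  \label{eq:unipotent}
  y'\mapsto y'+ay,\qquad z'\mapsto z'+bz,\qquad w\mapsto w-az-by^2.
\end{equation}
Then $T$ normalizes $U$. It scales $a$ by $\alpha=\tau^2t_3^{-1}$ and $b$
by $\omega^2$, where $\omega=\tau(t_1t_2)^{-1}$. Since
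$\alpha,\omega,t_1,\tau$ form a basis of the character lattice,
$B=T\ltimes U$ is a Borel subgroup of
\begin{equation*}
  G=\op{PGL}_2\times\op{SL}_2\times(\DC^*)^2.
\end{equation*}
The rational function
\begin{equation*}
  F=w+\frac{y'z}{y}+\frac{z'y^2}{z}
\end{equation*}
is $U$-invariant and is scaled by $\tau^2$.

Let $Y^\circ=W^\circ\times\DC\subset\DC^6$ be the $B$-stable open subset
where $(y,y')\ne0$ and $(z,z')\ne0$. Here the factor $\DC$ has the
coordinate $w$. We compactify $W^\circ$ first.

The blow-up of $\DP^2$ at the origin of $\DC^2$ is a $\DP^1$-bundle over
$\DP^1$, and $\DC^2\setminus\{0\}$ is the complement of two disjoint
sections. Let $\DF_y$ and $\DF_z$ be the copies of this surface belonging
to the planes with coordinates $(y,y')$ and $(z,z')$. Let $D\subset\DF_y$
be the fiber over $[y:y']=[0:1]$. Define $W$ to be the blow-up of
$\DF_y\times\DF_z\times\DP^1$ along $D\times\DF_z\times\{0\}$, where $u$ is
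the affine coordinate on the last factor. The group $B$ acts linearly on
the two planes and on $u$, and it preserves the center, so it acts on $W$.

Let $\partial W$ be the reduced divisor consisting of the preimages of the
four sections, the divisor $u=\infty$, and the strict transform of $u=0$.
Setting $v=y/u$ identifies $W\setminus\partial W$ with $W^\circ$.

Let $Y\to W$ be the $\DP^1$-bundle obtained by adding a section at
infinity to the total space of $\mathcal{O}_W(3\,\partial W)$. The
canonical trivialization over $W^\circ$ identifies $Y^\circ$ with an open
subset of $Y$. The functions $z$ and $y^2$ have poles of order at most two
along $\partial W$, so they are sections of $\mathcal{O}_W(3\,\partial W)$.
Hence \eqref{eq:weights} and \eqref{eq:unipotent} extend to an action of
$B$ on $Y$.

By construction, $Y$ is a smooth projective toric sixfold for the torus on
which all six coordinates are non-zero. The function $w$ has order $1$
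along the zero section, order $-1$ along the section at infinity, and
order $-3$ along each of the other components of $Y\setminus Y^\circ$.

\subsection{Orbits}

The element $\iota=(1,1,1,-1)\in T$ is central in $B$ and acts trivially on
$Y$. Consider the following $B$-stable subsets of $Y^\circ$:
\begin{align*}
  O_0&=\{u=v=z=0,\ w\ne0\}, & O_1&=\{v=z=0,\ uw\ne0\},\\
  O_2&=\{u=z=0,\ vw\ne0\}, & O_3&=\{yz\ne0,\ F\ne0\}.
\end{align*}

\begin{lemma}
  \label{l:orbits}
  \begin{enumerate}
  \item The group $B$ has finitely many orbits on $Y$.
  \item Each $O_i$ is a single orbit, and the component group of its
    stabilizer has order two and is generated by $\iota$. The stabilizer of
    a point of $O_3$ is $\langle\iota\rangle$.
  \item If $x\in Y$ lies in none of the $O_i$, then $\iota\in B_x^0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The morphism $([y:y'],[z:z']):Y\to\DP^1\times\DP^1$ is $B$-equivariant,
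  and each $B$-orbit in its target contains a $T$-fixed point. So every
  $B$-orbit in $Y$ meets the preimage of the four fixed points. This
  preimage is the union of six smooth toric fourfolds $Y'$. Each of them is
  the closure of the locus where one of $u,v,y'$ and one of $z,z'$ vanish.
  The remaining four coordinates are coordinates on the open torus of $Y'$.

  In each of the six cases, the characters of these four coordinates form a
  basis of the character lattice of $T/\langle\iota\rangle$, which is
  generated by $t_1,t_2,t_3,\tau^2$. Indeed, $w$ is always among them.
  Modulo $\tau^2$, and written additively in the basis $t_1,t_2,t_3$, the
  others are
  \begin{equation*}
    u=(1,0,0),\quad v=(0,1,0),\quad y'=(1,1,-1),\quad
    z=(0,0,1),\quad z'=(-2,-2,1).
  \end{equation*}
  Any two of the first three vectors together with one of the last two have
  determinant $\pm1$. So $T/\langle\iota\rangle$ acts on each $Y'$ as its
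  open torus. This proves (a).

  The group $U$ acts freely on $O_3$, with the slice $y'=z'=0$, and $T$
  acts transitively on this slice with stabilizer $\langle\iota\rangle$. On
  $O_0$, $O_1$ and $O_2$ the group $U$ acts trivially, and $T$ acts
  transitively. The stabilizer in $T$ is $\langle\iota\rangle$ for $O_1$
  and $O_2$. For $O_0$ it is
  \begin{equation*}
    T_0=\{(\lambda,\lambda^{-1},1,\pm1)\}=\DC^*\times\langle\iota\rangle.
  \end{equation*}
  This proves (b).

  For (c) we may assume that $x$ lies in some $Y'$. Suppose first that
  $x\notin Y^\circ$ or that $w(x)=0$. Then $x$ lies on a toric divisor of
  $Y'$ along which $w$ has odd order. The corresponding cocharacter $\rho$
  of $T/\langle\iota\rangle$ fixes $x$, and its pairing with $\tau^2$ is
  odd. So $\rho^2$ lifts to a cocharacter of $T$ that fixes $x$ and maps
  $-1$ to $\iota$. Hence $\iota\in B_x^0$.

  Now let $x\in Y'\cap Y^\circ$ and $w(x)\ne0$. If $y=z'=0$ at $x$, then
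  $z\ne0$, and a suitable $(a,0)\in U$ changes $w$ to $0$ and fixes the
  other coordinates. If $y'=z=0$, then $y\ne0$, and a suitable $(0,b)$ does
  the same. In both cases we are back in the previous situation. If
  $y'=z'=0$, then $x\in O_3$. If $y=z=0$, then $x\in O_0\cup O_1\cup O_2$.
\end{proof}

\subsection{The Odd Block}

Since $\iota$ is central and acts trivially on $Y$, it defines an
involution of the identity functor of $\dcb_{B,c}(Y)$. The category is
therefore the product of two blocks, on which $\iota$ acts by $+1$ and by
$-1$. We call objects of the second block \define{odd}.

Restriction to a $B$-stable locally closed subset, with $*$ or with $!$,
preserves odd objects. By Lemma~\ref{l:orbits}, both restrictions of an odd
object vanish on every orbit other than $O_0,\dots,O_3$. Each $O_i$ carries
exactly one irreducible odd equivariant local system. It has rank one and
is self-dual, and on $O_3$ it is $F^*\sgn$. So there are exactly four
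simple odd perverse sheaves $L_0,\dots,L_3$, and they are self-dual. Their
Poincar\'e matrix $C_-$ is symmetric and is a diagonal block of the
Poincar\'e matrix of $Y$.

\begin{proposition}
  \label{p:matrix}
  Put $r=(1-q^2)^{-1}$. There is a polynomial $c$ of degree at most three
  such that
  \begin{equation*}
    C_-=
    \begin{pmatrix}
      r  & qr   & qr   & q\\
      qr & r    & q^2r & 0\\
      qr & q^2r & r    & 0\\
      q  & 0    & 0    & c
    \end{pmatrix}.
  \end{equation*}
\end{proposition}

\begin{proof}
  Identify $S=\DC^3$ with the subvariety $y'=z'=w=1$ of $Y^\circ$. It is
  stable under $T_0$, and $T\times_{T_0}S$ is the open subset
  $y'z'w\ne0$ of $Y^\circ$. The subgroup $\DC^*\subset T_0$ acts on $S$ as
  in subsection~\ref{sec:local}, and $F|_S=f$. Restriction to $S$, followed
  by the shift $[-3]$, defines a functor
  $\dcb_{B,c}(Y)\to\dcb_{\DC^*,c}(S)$. It is a shifted smooth pullback of
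  stacks, so it preserves intersection complexes and commutes with both
  restrictions to $B$-stable subsets. It maps
  \begin{equation*}
    L_0\mapsto\delta=k_{\{0\}},\qquad
    L_1\mapsto k_{\ell_1}[1],\qquad
    L_2\mapsto k_{\ell_2}[1],\qquad
    L_3\mapsto\cK.
  \end{equation*}

  Let $\Sigma=O_0\cup O_1\cup O_2$. Then
  $\Sigma=T\times_{T_0}(\ell_1\cup\ell_2)$, and the unipotent group $U$
  acts trivially on $\Sigma$. So our functor identifies the odd block of
  $\dcb_{B,c}(\Sigma)$ with $\dcb_{\DC^*,c}(\ell_1\cup\ell_2)$. The sheaves
  $L_0,L_1,L_2$ are extensions by zero from $\Sigma$, because odd objects
  vanish on $\ol\Sigma\setminus\Sigma$. By adjunction, $\Ext(L_i,L_j)$ can
  therefore be computed $\DC^*$-equivariantly on $S$ whenever $i\le2$.

  The series $r$ is the Poincar\'e series of $\Ho^*(B\DC^*)$. For an
  equivariant complex $N$ on $\ell_i$, the group $\Ext(k_{\ell_i},N)$ is the
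  equivariant cohomology of the stalk of $N$ at the origin, and
  $\Ext(\delta,N)$ is that of the costalk. The costalk of $k_{\ell_i}$ at
  the origin is $k[-2]$. This gives the upper left $3\times3$ block.

  By Lemma~\ref{l:local}, for $i=1,2$ we have
  \begin{equation*}
    \Ext(L_i,L_3)=\Ext(k_{\ell_i}[1],j_{i!}k)=0,
  \end{equation*}
  and
  \begin{equation*}
    \Ext^n(L_0,L_3)=\Ext^n(\delta,j_{1!}k)=\Ho^{n-1}_{\DC^*}(\DC^*).
  \end{equation*}
  The last group is $k$ for $n=1$ and zero otherwise.

  It remains to bound $\Ext(L_3,L_3)$, for which we use
  \eqref{eq:orbits}. Only the four orbits $O_i$ contribute. The orbit $O_3$
  contributes $k$ in degree $0$. By Lemma~\ref{l:local}, each of $O_1$ and
  $O_2$ contributes $\Ext(k[2],k)$, which is $k$ in degree $2$. The stalk
  of $\cK$ at the origin is an extension of $\delta[1]$ by $\delta[2]$.
  Since $\Ext(L_0,L_3)$ lives in degree $1$, the contribution of $O_0$
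  lives in degrees $2$ and $3$. Hence $\Ext^n(L_3,L_3)=0$ for $n>3$.
\end{proof}

\subsection{Non-Formality}

\begin{theorem}
  \label{t:counterexample}
  The $G$-variety $X=G\times_BY$ is smooth, connected and projective. It
  has dimension eight, complexity two, and finitely many orbits. The
  triangulated categories $\dcb_{G,c}(X)$ and $\dgPer(\Ext(\IC_G(X)))$ are
  not equivalent.
\end{theorem}

\begin{proof}
  The variety $X$ is a fiber bundle over $G/B=\DP^1\times\DP^1$ with fiber
  $Y$. It is projective because $Y$, being smooth and projective, has a
  $B$-linearized ample line bundle. The $G$-orbits in $X$ correspond to the
  $B$-orbits in $Y$, so there are finitely many. Let $TU^-$ be the opposite
  Borel subgroup. Then $U^-\times Y$ is open in $X$, so the complexity of
  $X$ is the codimension of a general $T$-orbit in $Y$, which is $6-4=2$.

  The induction equivalence $\dcb_{G,c}(X)\cong\dcb_{B,c}(Y)$ of
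  \cite[2.6.3]{BL} matches the simple perverse sheaves up to a common
  shift. So $X$ and $Y$ have the same Poincar\'e matrix.

  Suppose that the two categories in the theorem are equivalent. By
  Proposition~\ref{p:obstruction}, the block $C_-$ then has an inverse with
  entries in $\DQ[q]$. Proposition~\ref{p:matrix} gives
  \begin{equation*}
    C_-\begin{pmatrix}-q-q^3\\ q^2\\ q^2\\ 1\end{pmatrix}
    =\begin{pmatrix}0\\0\\0\\ c-q^2-q^4\end{pmatrix}.
  \end{equation*}
  Multiplying by $C_-^{-1}$ and comparing the last entries shows that
  $c-q^2-q^4$ is a unit in $\DQ[q]$. But $\deg c\le3$, so this polynomial
  has degree four, a contradiction.
\end{proof}

\begin{remark}
  The bound $\dim Z\git R\le1$ in Theorem~\ref{t:slices} is also sharp. The
  proof of Theorem~\ref{t:complexity-one} shows that every orbit of the
  variety $X$ above contains a point with a slice $(R,Z)$ satisfying
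  $\dim Z\git R\le2$. The failure of pointwise purity is visible in part
  (a) of the proof of Lemma~\ref{l:local}. The class in degree $1$ there
  comes from the intersection point of the two acyclic lines, so it has
  weight $0$.
\end{remark}

\end{document}
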